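\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ls}{\mathbb L}
\newcommand{\Hs}{\mathbb H}
\newcommand{\Bs}{\mathbb B}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
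\newcommand{\cF}{\mathscr F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\dl}{\frac{\dd\lambda}{\lambda}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[3D Navier--Stokes equations with a local energy-conserving noise]{Almost sure global well-posedness of the 3D Navier--Stokes equations with a local energy-conserving noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic Navier--Stokes equations, regularization by noise, Stratonovich noise, critical spaces, global well-posedness, pathwise uniqueness}
\subjclass[2020]{Primary 60H50; Secondary 35Q30, 35B44, 60H15, 76D03}

\begin{abstract}
We study whether a multiplicative noise can make the three-dimensional Navier--Stokes equations well posed. We construct a Stratonovich noise, white in time, which depends on the velocity only through its value at the same point and is orthogonal to it. The energy identity is therefore the deterministic one. For one fixed noise of this kind, and every initial velocity in a critical Besov space containing $H^{1/2}$, the solution is global with probability one. The noise can be chosen invariant under the Navier--Stokes scaling, or equal to zero below any prescribed speed. If its correlation length decreases fast enough with the speed, we also obtain existence, pathwise uniqueness and H\"older dependence for all data of finite energy. As applications, the noise removes the blow-up in Tao's averaged equation and the non-uniqueness found by Albritton, Bru\'e and Colombo. The proofs rest on an endpoint version of the estimates of Agresti, Germ and Veraar for non-trace-class noise.
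\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

A central question of stochastic fluid dynamics is whether noise improves the well-posedness of the three-dimensional Navier--Stokes equations; see \cite{Fla11,Fla15,BF20}. It has two parts. One would like the noise to exclude blow-up of regular solutions, and to give uniqueness for data of finite energy. Without noise, the energy identity and the standard estimates for the nonlinearity give neither. Tao \cite{Tao16} found an averaged equation which shares these properties and blows up. Albritton, Bru\'e and Colombo \cite{ABC22} found a force for which Leray--Hopf solutions are not unique.

There are two main lines of work on blow-up. The first uses transport noise, which conserves energy. It began with \cite{Gal20,FL21,FGL21}, was applied to averaged equations in \cite{Lan24}, and recently led to Agresti's theorem \cite{Agr26} on global smooth solutions of the 3D Navier--Stokes equations. These results hold with high probability, for a noise chosen in terms of that probability and of the size of the data. The second line uses It\^o noise which changes the energy. Results with probability close to one were obtained in \cite{GV14,BK26}. Lyapunov function arguments reach probability one \cite{RTW24,HLL24,BMX25,BZZ26}, for noise which is typically of the form $\varphi(\|u\|)\,u\,\dd w$ with a Sobolev norm of the whole solution. The force at one point then reacts instantly to the velocity everywhere else. A local noise which prevents blow-up was recently found for scalar heat equations \cite{CZ26}.

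Less is known about uniqueness. A conservative noise restores it for a dyadic model \cite{BFM10}. For the forced Navier--Stokes equations, non-uniqueness of Leray--Hopf solutions survives a linear multiplicative noise \cite{HZZ24}.

These works leave the following form of the question open.

\smallskip
\noindent\emph{Is there a Brownian noise which acts pointwise on the velocity, conserves energy, and makes the 3D Navier--Stokes equations globally well posed with probability one?}
\smallskip

We show that there is, for both parts of the question. On $\cO=\R^3$ or $\cO=\T^3$ we consider
\begin{equation}\label{eq:intro}
\left\{
\begin{aligned}
\dd u&=\big[\Delta u-\PP\dv(u\otimes u)+f\big]\,\dd t+\sum_{n\ge1}\PP\big[g_n(\cdot,u)\big]\circ\dd w_n,\\
u(0)&=u_0,
\end{aligned}\right.
\end{equation}
where $\PP$ is the Helmholtz projection and the $w_n$ are independent Brownian motions. The functions $g_n:\cO\times\R^3\to\R^3$ satisfy $y\cdot g_n(x,y)=0$. Our noise is a random Coriolis force whose strength grows, and whose correlation length shrinks, with the local speed $|u(t,x)|$.

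The starting point is the theory of reaction-diffusion equations with non-trace-class noise by Agresti, Germ and Veraar \cite{AGVa,AGVb}. They estimate a multiplicative noise in a space of negative smoothness, in a scaling-sharp way, by a Lebesgue norm of its coefficient and a norm of its spectrum which is weaker than the trace. This lets them treat noise of infinite trace. We use the same idea for a noise whose trace is large and whose weaker norm is small. We also follow their way of passing from an a priori bound to global existence for critical data, by restarting at a positive time and applying a blow-up criterion.

\subsection{Scaling and the choice of the noise}\label{ss:scaling}
This subsection is heuristic and is not used in the proofs.

\emph{The corrector.} Consider the force $\kappa|u|\,u\times\circ\,\dd W$, where the components of $W(1,x)$ are independent, have variance one, and have correlation length $1/N$. For large $N$ its It\^o--Stratonovich corrector is close to
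\[
-\tfrac23\kappa^2\,\PP(|u|^2u).
\]
In It\^o form the equation thus has a cubic drift, a quadratic flux and a quadratic noise. These orders satisfy the fully critical relations of \cite[Subsection 1.1]{AGVa}. A sufficiently strong cubic friction makes the deterministic equations globally regular \cite{RZ09,HR17}. Here, however, the martingale returns exactly the energy which the corrector removes. The energy identity does not see the friction.

\emph{The martingale.} For a noise with Fourier coefficients $\mu$, the bound of \cite{AGVb}, see \cite[Theorem 2.4]{AGVa}, has the form
\begin{equation}\label{eq:AGV}
\|M_gR_\mu\|_{\gamma(L^2,H^{-s,q})}\lesssim\|\mu\|_{\ell^\zeta}\|g\|_{L^\eta},
\qquad \frac s3+\frac1q=\frac1\eta+\frac12-\frac1\zeta .
\end{equation}
Here $M_g$ is multiplication by $g$ and $R_\mu$ is the square root of the covariance. If a unit trace is spread over $N^3$ modes, then $\|\mu\|_{\ell^6}\approx N^{-1}$. The endpoint $s=1$, $\eta=q$, $\zeta=6$ therefore suggests that the stochastic convolution has size $\kappa|u|^2/N$. For fixed $N$ this is small compared with $|u|$ only while $|u|\ll N/\kappa$. We remove this restriction by letting $N$ depend on the speed:
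\[
N\gtrsim\Lambda|u(t,x)|,\qquad \Lambda\gg\kappa .
\]
The choice $N\approx\Lambda|u|$ is the one imposed by the scaling $u\mapsto cu(c^2t,cx)$.

The endpoint is not covered by \eqref{eq:AGV}, and neither is a variable $N$. Lemma \ref{l:convolution} gives the required bound, starting from the two cases $\zeta=2$ and $\zeta=\infty$ which are interpolated in \cite{AGVb}. The resulting estimate is linear in $u$ and has a small constant. It can thus be absorbed for data of any size, with no exceptional event.

Stabilization by skew-symmetric noise goes back to \cite{ACW83}. The principle that high-frequency noise has a large corrector and a small martingale part is due to Galeati \cite{Gal20} and Flandoli--Luo \cite{FL21}. Stochastic convolutions were used to quantify it in \cite{FGL24}, and a state-dependent intensity appears in \cite{FLL24}. The new feature here is the state-dependent correlation length.

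\subsection{Illustration: well-posedness in the energy space}
The next statement is a special case of Theorem \ref{t:energy}. Blackboard letters denote spaces of divergence-free fields.

\begin{theorem}\label{t:intro}
Let $\cO\in\{\R^3,\T^3\}$ and $R\ge1$. There are smooth functions $g_n:\cO\times\R^3\to\R^3$ with
\begin{gather*}
y\cdot g_n(x,y)=0,\qquad g_n(x,y)=0\ \text{ for }|y|\le R,\\
\|(g_n(x,y)-g_n(x,y'))_{n\ge1}\|_{\ell^2}\le C(|y|+|y'|)|y-y'|,
\end{gather*}
for which the following holds. For every $u_0\in\Ls^2$ and $f\in L^\infty_{\loc}([0,\infty);\Ls^2)$, equation \eqref{eq:intro} has a pathwise unique global finite-energy solution in the sense of Definition \ref{d:solution}. Almost surely,
\begin{equation}\label{eq:energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\,\dd s=\|u_0\|_{L^2}^2+2\int_0^t\langle f,u\rangle\,\dd s,\qquad t\ge0,
\end{equation}
and
\begin{equation}\label{eq:regular}
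u\in L^r_{\loc}((0,\infty);\Hs^1)\cap C((0,\infty);\Hs^\theta)\qquad\text{for all }r<\infty,\ \theta<1 .
\end{equation}
\end{theorem}

By \eqref{eq:regular}, the solution lies in the subcritical Serrin class $C((0,\infty);L^4)$. The quadratic growth of $g_n$ is the critical growth admitted in the local theory of \cite{AV24}. Further results are:
\begin{itemize}
\item Global existence for a noise with the exact Navier--Stokes scaling -- Theorem \ref{t:global} and Remark \ref{r:scaling}.
\item H\"older dependence on finite-energy data -- Theorem \ref{t:energy}.
\item Two settings in which the deterministic equation is known to be ill posed -- Section \ref{s:appl}.
\end{itemize}
Our noise is nonlinear and is designed for this purpose. We make no claim about the deterministic equations, or about probability one for linear transport noise.

Section \ref{s:main} contains the construction and the main statements, Section \ref{s:appl} the applications, and Section \ref{s:proofs} the proofs.

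\section{Main results}\label{s:main}

\subsection{Setting}

\subsubsection{Function spaces}
Let $\cO=\R^3$ or $\cO=\T^3=\R^3/\mathbb Z^3$. We write $\|\cdot\|_q$ for the norm of $L^q(\cO)$ and $\langle\cdot,\cdot\rangle$ for the $L^2$-pairing. The projection $\PP$ has symbol $\Pi(k)=I-k\otimes k/|k|^2$, with $\Pi(0)=I$. The spaces $\Ls^q$, $\Hs^s$ and $\Bs^s_{2,p}$ consist of the divergence-free fields in $L^q$, $H^{s,2}$ and $B^s_{2,p}$. We denote $\gamma$-radonifying operators by $\gamma(\cdot,\cdot)$ and Hilbert--Schmidt norms of operators into $L^2$ by $\|\cdot\|_{\HS}$. The filtered probability space $(\Omega,\cF,(\cF_t),\Prob)$ satisfies the usual conditions.

\subsubsection{The noise term}
Fix a real radial $\varrho\in C_c^\infty(\{|x|<1/4\})$ and a real $\chi\in C_c^\infty((1,2))$ with
\[
\int_{\R^3}\varrho^2\,\dd x=1,\qquad\int_0^\infty\chi(s)^2\,\frac{\dd s}s=1 .
\]
Put $\varrho_N(x)=N^{3/2}\varrho(Nx)$ and $Q_N=\varrho_N*\varrho_N$. On $\T^3$ only $N\ge1$ occurs, and these functions are periodized. In both cases
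\begin{equation}\label{eq:Q}
|Q_N|\le Q_N(0)=1,\qquad\|Q_N\|_1\lesssim N^{-3}.
\end{equation}
For $\lambda>0$, $y\in\R^3$ and the standard basis $e_1,e_2,e_3$, set
\[
\phi_\lambda(y)=\chi(|y|/\lambda)\,|y|\,y,\qquad\phi^a_\lambda(y)=\phi_\lambda(y)\times e_a .
\]

\begin{assumption}\label{a:noise}
Let $\kappa,\Lambda\ge1$ and $R\ge0$, with $R\ge1$ if $\cO=\T^3$. The function $N:[R,\infty)\to[0,\infty)$ is continuous and satisfies $N(\lambda)\ge\Lambda\lambda$.
\end{assumption}

Here $\kappa$ is the intensity, $R$ is the speed below which the noise is off, and $1/N(\lambda)$ is the correlation length at speeds of order $\lambda$. Let $(h_n)_{n\ge1}$ be an orthonormal basis of
\[
\cU=L^2\big((R,\infty)\times\cO,\tfrac{\dd\lambda}\lambda\,\dd\xi;\R^3\big),
\]
and let $\cW=\sum_nh_nw_n$ be the associated cylindrical Brownian motion. Define
\begin{equation}\label{eq:defg}
g_n(x,y)=\kappa\int_R^\infty\phi_\lambda(y)\times\big(\varrho_{N(\lambda)}*h_n(\lambda,\cdot)\big)(x)\,\dl .
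\end{equation}
Then $y\cdot g_n(x,y)=0$, and $g_n(x,y)=0$ for $|y|\le R$. If $R>0$, each $g_n$ is smooth. By Parseval's identity,
\begin{equation}\label{eq:cov}
\sum_ng_n(x,y)\otimes g_n(x',y')=\kappa^2\sum_{a=1}^3\int_R^\infty Q_{N(\lambda)}(x-x')\,\phi^a_\lambda(y)\otimes\phi^a_\lambda(y')\,\dl .
\end{equation}
The noise operator and its It\^o--Stratonovich corrector are
\[
G(u)h_n=\PP g_n(\cdot,u),\qquad
\cC(u)=\frac12\sum_n\PP\big[D_yg_n(\cdot,u)\,\PP g_n(\cdot,u)\big].
\]
Lemma \ref{l:basic} shows that the series converges weakly in $L^{4/3}$ for $u\in L^4$.

\subsubsection{The convective term}
We allow a class of quadratic terms which includes Tao's.

\begin{assumption}\label{a:B}
The map $B:\Hs^1\times\Hs^1\to\Hs^{-1}$ is bilinear and $\langle B(u,u),u\rangle=0$. There is $K\geq0$ such that, for $u,w\in\Hs^1$ and $q\in\{2,3\}$,
\[
\|B(u,w)\|_{H^{-1,q}}\le K\|u\|_{2q}\|w\|_{2q},\qquad
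\|B(u,u)\|_2\le K\|u\|_6\|\nabla u\|_3 .
\]
\end{assumption}

By H\"older's inequality this holds for $B(u,w)=\PP\dv(u\otimes w)$. As usual, the Stratonovich equation is understood in its It\^o form
\begin{equation}\label{eq:SNS}
\dd u=\big[\Delta u-B(u,u)+\cC(u)+f\big]\,\dd t+G(u)\,\dd\cW .
\end{equation}
Throughout, $f\in L^1_{\loc}([0,\infty);\Ls^2)$ is deterministic.

\begin{definition}\label{d:solution}
Let $\tau\ge t_0\geq 0$ be a bounded stopping time. A progressively measurable process $u$ is a \emph{finite-energy solution} on $[t_0,\tau]$ if a.s.
\[
u\in C([t_0,\tau];\Ls^2)\cap L^2(t_0,\tau;\Hs^1)\cap L^4(t_0,\tau;L^4)
\]
and the time-integrated form of \eqref{eq:SNS} holds in distributions. It is \emph{global} if this holds on $[0,T]$ for all $T<\infty$. A global solution is \emph{regular} if in addition a.s.
\[
u\in L^8(0,T,t\,\dd t;\Hs^1)\cap C([0,T];\Bs^{1/2}_{2,8})\qquad\text{for all }T<\infty .
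\]
\end{definition}

By \eqref{eq:cov}, $\sum_n|g_n(x,y)|^2\le2\kappa^2|y|^4$, with equality for $|y|\ge2R$. Hence the $L^4$-condition is the usual requirement that the noise coefficient lie in $L^2(t_0,\tau;L^2(\cO;\ell^2))$.

\subsection{Global existence for critical initial data}

\begin{theorem}[Absence of blow-up]\label{t:global}
There are constants $C_0\ge3$ and $C$, depending only on $\varrho$ and $\chi$, with the following property. Let Assumptions \ref{a:noise} and \ref{a:B} hold with
\begin{equation}\label{eq:large}
\kappa\ge C_0(1+K),\qquad\Lambda\ge C_0\kappa .
\end{equation}
Let $f\in L^\infty_{\loc}([0,\infty);\Ls^2)$ and let $u_0:\Omega\to\Bs^{1/2}_{2,8}$ be $\cF_0$-measurable. Then \eqref{eq:SNS} has a unique global regular solution with $u(0)=u_0$. It satisfies \eqref{eq:energy} and \eqref{eq:regular} a.s. If $u_0\in\Hs^1$ is deterministic, then for all $T<\infty$
\begin{equation}\label{eq:moment}
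\kappa^4\,\E\int_0^T\|u\|_6^6\,\dd t\le C\Big(\|\nabla u_0\|_2^2+\kappa^2\|u_0\|_4^4+\E\int_0^T\big(\|f\|_2^2+\kappa^4R^4\|u\|_2^2\big)\,\dd t\Big).
\end{equation}
\end{theorem}

The space $\Bs^{1/2}_{2,8}$ is critical and contains $\Hs^{1/2}$. Condition \eqref{eq:large} does not involve $u_0$, $f$, $T$ or $R$.

\begin{remark}[Scale invariance]\label{r:scaling}
Let $\cO=\R^3$, $R=0$ and $N(\lambda)=\Lambda\lambda$. The map $u\mapsto cu(c^2t,cx)$ replaces $g_n(x,y)$ by $c^2g_n(cx,y/c)$. Since $c^2\phi_\lambda(y/c)=\phi_{c\lambda}(y)$, the covariance \eqref{eq:cov} is unchanged. It is also invariant under translations and rotations. Thus \eqref{eq:intro} has the scaling and the energy identity of the deterministic equations.
\end{remark}

\subsection{Well-posedness for data of finite energy}

\begin{theorem}[Existence, uniqueness and regularization]\label{t:energy}
Let $B(u,w)=\PP\dv(u\otimes w)$. Let Assumption \ref{a:noise} and \eqref{eq:large} hold, and suppose that
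\begin{equation}\label{eq:fast}
N(\lambda)\ge\exp(\lambda^5)\qquad\text{for all }\lambda\geq R .
\end{equation}
Then for all $u_0\in\Ls^2$ and $f\in L^1_{\loc}([0,\infty);\Ls^2)$ there is a pathwise unique global finite-energy solution of \eqref{eq:SNS} with $u(0)=u_0$. It satisfies \eqref{eq:energy}. Moreover:
\begin{enumerate}[\rm(1)]
\item {\rm(Regularization)} If $f\in L^\infty_{\loc}((0,\infty);\Ls^2)$, then \eqref{eq:regular} holds a.s.
\item {\rm(Dependence on the data)} Let $u_1,u_2$ be solutions with forces $f_1,f_2$, and suppose that $\|u_i(0)\|_2+\|f_i\|_{L^1(0,T;L^2)}\le M$. Then
\begin{equation}\label{eq:holder}
\E\sup_{t\le T}\|u_1-u_2\|_2^2+\E\int_0^T\big(\|\nabla(u_1-u_2)\|_2^2+\|u_1-u_2\|_4^4\big)\,\dd t\le C\delta^{1/4},
\end{equation}
where $\delta=\E\|u_1(0)-u_2(0)\|_2^2+\|f_1-f_2\|_{L^1(0,T;L^2)}$, and $C$ depends only on $M$, $T$ and the noise.
\end{enumerate}
\end{theorem}

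We have not tried to optimize \eqref{eq:fast}. We do not know whether uniqueness for all $u_0\in\Ls^2$ holds for the scale-invariant noise of Remark \ref{r:scaling}.

\section{Applications}\label{s:appl}

\subsection{Removing a blow-up}

\begin{example}[Tao's averaged equation]
Let $\cO=\R^3$. In \cite[Theorem 1.5]{Tao16}, Tao constructs a bilinear operator $\widetilde B$ with $\langle\widetilde B(u,u),u\rangle=0$, and a divergence-free Schwartz field $u_0$, such that $\partial_tu=\Delta u-\widetilde B(u,u)$ has no global mild solution in $\Hs^{10}$. The operator is an average of the Navier--Stokes nonlinearity over rotations, dilations in a compact range, and Fourier multipliers of order zero. By Mikhlin's theorem it satisfies Assumption \ref{a:B}.

The same argument and the Leibniz rule give $\|\widetilde B(u,u)\|_{H^9}\lesssim\|u\|_4\|u\|_{H^{10,4}}$. Hence deterministic solutions satisfy
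\[
\frac{\dd}{\dd t}\|u\|^2_{H^{10}}\lesssim(1+\|u\|_4^8)\|u\|_{H^{10}}^2 .
\]
So without noise there is no global regular solution starting from $u_0$. With the noise of Theorem \ref{t:global} there is one almost surely, and it obeys the same energy identity.
\end{example}

\subsection{Restoring uniqueness}

\begin{example}[The force of Albritton, Bru\'e and Colombo]
In \cite{ABC22}, two distinct Leray--Hopf solutions on $\R^3$ are constructed with $u_0=0$ and the same force in $L^1(0,T;L^2)$. For small times both have the form $t^{-1/2}U(x/\sqrt t,\log t)$ with $U$ bounded in $H^1$. Thus $\|u(t)\|_4^4\lesssim t^{-1/2}$, and both belong to the class of Definition \ref{d:solution}. With the noise of Theorem \ref{t:energy}, the same data have exactly one solution in this class.
\end{example}

\subsection{Flows of bounded speed}

\begin{example}
Suppose that a deterministic finite-energy solution satisfies $|u|\le R$ on $[0,T]\times\cO$. Then $G(u)=0$ and $\cC(u)=0$, so $u$ also solves \eqref{eq:SNS}. By Proposition \ref{p:stability} it is the solution of Theorem \ref{t:energy} on $[0,T]$. Since $R$ is arbitrary, well-posedness is obtained without altering any flow whose speed stays below a prescribed bound.
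\end{example}

\section{Proofs of the main results}\label{s:proofs}

Until Subsection \ref{ss:stability}, implicit constants depend only on $\varrho$, $\chi$ and the exponents displayed, unless stated otherwise. We put $\beta=\frac23\kappa^2$.

\subsection{The noise coefficient and the corrector}
For an interval $I\subseteq(R,\infty)$ and a family $(F_\lambda)$, write $|F_\lambda|_I=(\int_I|F_\lambda|^2\,\dd\lambda/\lambda)^{1/2}$. Since $\phi_\lambda(y)=\lambda^2\phi_1(y/\lambda)$, we have, for $k\in\{0,1,2\}$, $j\in\{-1,0,1\}$ and $y\ne0$,
\begin{equation}\label{eq:phi}
|D^k\phi_\lambda(y)|\lesssim\lambda^{2-k}\one_{\{\lambda<|y|<2\lambda\}},\qquad
|\lambda^jD^k\phi_\lambda(y)|_I\lesssim|y|^{2+j-k}\one_{\{|y|<2\sup I\}} .
\end{equation}
Differences are estimated by integrating \eqref{eq:phi} along a segment. We write $G_I$ for the operator obtained by restricting the integral in \eqref{eq:defg} to $I$.

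Let $\mu_N$ be the probability measure with $Q_N(x)=\int e^{ik\cdot x}\mu_N(\dd k)$. Its density is $N^{-3}|\widehat\varrho(k/N)|^2$, with respect to $(2\pi)^{-3}\dd k$ if $\cO=\R^3$ and to counting measure on $2\pi\mathbb Z^3$ if $\cO=\T^3$. Define
\[
\PP_NF=\int e^{-ik\cdot x}\,\PP(e^{ik\cdot x}F)\,\mu_N(\dd k).
\]
This is the Fourier multiplier with symbol $\int\Pi(\cdot+k)\,\mu_N(\dd k)$. For $q\in(1,\infty)$,
\begin{equation}\label{eq:MZ}
\big\||\PP_{N(\lambda)}F_\lambda|_I\big\|_q\lesssim\big\||F_\lambda|_I\big\|_q .
\end{equation}
Indeed, Jensen's inequality gives $|\PP_NF|^2\le\int|\PP(e^{ik\cdot x}F)|^2\mu_N(\dd k)$. It remains to use that $\PP$ is bounded on $L^q(\cO;H)$ for the Hilbert space $H=L^2(\mu_{N(\lambda)}(\dd k)\,\dd\lambda/\lambda)$.

\begin{lemma}\label{l:basic}
For $u\in L^4$ we have $\cC(u)=\cC_{(R,\infty)}(u)$, where
\begin{equation}\label{eq:corrector}
\cC_I(u):=\frac{\kappa^2}2\,\PP\sum_{a=1}^3\int_ID\phi^a_\lambda(u)\,\PP_{N(\lambda)}\phi^a_\lambda(u)\,\dl .
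\end{equation}
For $q\in(1,\infty)$,
\begin{align}
\|G_I(u)-G_I(w)\|_{\gamma(\cU,L^q)}&\lesssim\kappa\,(\|u\|_{2q}+\|w\|_{2q})\|u-w\|_{2q},\label{eq:LipG}\\
\|\cC_I(u)-\cC_I(w)\|_q&\lesssim\kappa^2(\|u\|_{3q}+\|w\|_{3q})^2\|u-w\|_{3q}.\label{eq:LipC}
\end{align}
If $u\in\Ls^2\cap L^4$, then $G(u)^*u=0$ and $2\langle\cC(u),u\rangle+\|G(u)\|_{\HS}^2=0$.
\end{lemma}

\begin{proof}
By the square function description of $\gamma(\cU,L^q)$ and \eqref{eq:cov},
\begin{equation}\label{eq:square}
\|G_I(u)-G_I(w)\|_{\gamma(\cU,L^q)}\lesssim\kappa\big\||\phi_\lambda(u)-\phi_\lambda(w)|_I\big\|_q .
\end{equation}
Now \eqref{eq:LipG} follows from \eqref{eq:phi}.

Let $\psi\in\Ls^4$. The maps $h_n\mapsto g_n(\cdot,u)$ and $h_n\mapsto D_yg_n(\cdot,u)^\top\psi$ are Hilbert--Schmidt from $\cU$ to $L^2$. As functions of $(\lambda,\xi,a)$, their kernels are
\[
\kappa\,\varrho_{N(\lambda)}(\cdot-\xi)\,\phi^a_\lambda(u)\qquad\text{and}\qquad
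\kappa\,\varrho_{N(\lambda)}(\cdot-\xi)\,D\phi^a_\lambda(u)^\top\psi .
\]
Hence the series
\[
2\langle\cC(u),\psi\rangle=\sum_n\big\langle\PP g_n(\cdot,u),D_yg_n(\cdot,u)^\top\psi\big\rangle
\]
converges absolutely, and it can be computed by integrating over $(\lambda,\xi,a)$. Plancherel's theorem in $\xi$ gives, for $F,F'\in L^2$,
\[
\int_\cO\big\langle\PP[\varrho_N(\cdot-\xi)F],\varrho_N(\cdot-\xi)F'\big\rangle\,\dd\xi=\langle\PP_NF,F'\rangle .
\]
This proves \eqref{eq:corrector}.

By the Cauchy--Schwarz inequality in $\lambda$, the difference of the integrals in \eqref{eq:corrector} for $u$ and $w$ is a sum of two terms, bounded pointwise by
\begin{equation}\label{eq:twoterms}
|D\phi^a_\lambda(u)-D\phi^a_\lambda(w)|_I\,|\PP_{N(\lambda)}\phi^a_\lambda(u)|_I
\quad\text{and}\quad
|D\phi^a_\lambda(w)|_I\,|\PP_{N(\lambda)}[\phi^a_\lambda(u)-\phi^a_\lambda(w)]|_I .
\end{equation}
H\"older's inequality with exponents $3q$ and $3q/2$, together with \eqref{eq:MZ} and \eqref{eq:phi}, gives \eqref{eq:LipC}.

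Finally, $y\cdot g_n(x,y)=0$ gives $G(u)^*u=0$. Differentiating this identity yields $D_yg_n(x,y)^\top y=-g_n(x,y)$. The last claim follows by taking $\psi=u$ above.
\end{proof}

We shall apply It\^o's formula for $\|\cdot\|_2^2$ to processes with the path regularity of Definition \ref{d:solution}. Their drifts lie in $L^2_tH^{-1}+L^{4/3}_tL^{4/3}+L^1_tL^2$, and their diffusion coefficients are square integrable in the Hilbert--Schmidt norm. In this setting the formula follows by mollifying in space and passing to the limit. Lemma \ref{l:basic} then shows that every finite-energy solution satisfies \eqref{eq:energy}, started at $t_0$. In particular,
\begin{equation}\label{eq:L2}
\|u(t)\|_2\le\|u(t_0)\|_2+\|f\|_{L^1(t_0,t;L^2)}\quad\text{a.s.}
\end{equation}

For $L\ge R$ and $r>0$, put $\vartheta_L(r)=\int_L^\infty\chi(r/\lambda)^2\,\dd\lambda/\lambda$. Then $0\le\vartheta_L\le1$, and $\vartheta_L(r)=1$ for $r\ge2L$.

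\begin{lemma}[The corrector as a friction]\label{l:friction}
For $L\ge R$ and $u\in H^1$, define $\cE_L(u)$ by
\[
\cC_{(L,\infty)}(u)=-\beta\,\PP\big[\vartheta_L(|u|)|u|^2u\big]+\cE_L(u).
\]
Then for every $v\in H^2$,
\begin{align}
\|\cE_L(u)\|_2&\lesssim\kappa^2(\|u\|_6+\|v\|_6)^2\|u-v\|_6+\frac{\kappa^2}\Lambda\big(\|v\|_6\|\nabla v\|_3+\|v\|_6^3\big),\label{eq:E1}\\
\|\cE_L(u)\|_2&\lesssim\kappa^2\sup_{\lambda>L}\frac{\lambda^2}{N(\lambda)}\,\|u\|_{H^1}.\label{eq:E2}
\end{align}
\end{lemma}

\begin{proof}
Let $\iota=0$ if $\cO=\R^3$ and $\iota=1$ if $\cO=\T^3$. The measure $\mu_N$ is invariant under permutations and sign changes of the coordinates. So the $\mu_N$-average of $\Pi$ over $\{k\ne0\}$ is $\frac23I$. Moreover,
\[
|\Pi(k'+k)-\Pi(k)|\lesssim\frac{|k'|}{|k|},\qquad
\int_{k\ne0}\frac{\mu_N(\dd k)}{|k|}\lesssim\frac1N,\qquad
\mu_N(\{0\})\lesssim\frac\iota{N^3}.
\]
By Plancherel's theorem, $T_\lambda:=\PP_{N(\lambda)}-\frac23$ satisfies
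\begin{equation}\label{eq:T}
\|T_\lambda F\|_2\lesssim\min\Big\{\|F\|_2,\ \frac{\|\nabla F\|_2+\iota\|F\|_2}{N(\lambda)}\Big\}.
\end{equation}
Since $\phi_\lambda^a(y)$ is orthogonal to $y$, radial factors have zero derivative in this direction. Hence
\[
\sum_aD\phi^a_\lambda(y)\phi^a_\lambda(y)=\chi(|y|/\lambda)^2|y|^2\sum_a(y\times e_a)\times e_a=-2\chi(|y|/\lambda)^2|y|^2y .
\]
Thus $\cE_L(u)$ is given by \eqref{eq:corrector} with $I=(L,\infty)$ and $T_\lambda$ in place of $\PP_{N(\lambda)}$. As $|\lambda^{-1}D\phi_\lambda(y)|_I\lesssim1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Ebound}
\|\cE_L(u)\|_2^2\lesssim\kappa^4\sum_a\int_I\lambda^2\|T_\lambda\phi^a_\lambda(u)\|_2^2\,\dl .
\end{equation}
Apply the first bound in \eqref{eq:T} to $\phi^a_\lambda(u)-\phi^a_\lambda(v)$ and the second to $\phi^a_\lambda(v)$. Using $N(\lambda)\ge\Lambda\lambda$, $\iota\le\lambda$ and \eqref{eq:phi}, we find
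\[
\kappa^{-2}\|\cE_L(u)\|_2\lesssim\big\|(|u|+|v|)^2|u-v|\big\|_2+\Lambda^{-1}\big\||v||\nabla v|+|v|^3\big\|_2 .
\]
This implies \eqref{eq:E1}. For \eqref{eq:E2}, insert the second bound of \eqref{eq:T} into \eqref{eq:Ebound} and use
\[
|\nabla[\phi_\lambda(u)]|+|\phi_\lambda(u)|\lesssim\lambda(|\nabla u|+|u|)\one_{\{\lambda<|u|<2\lambda\}}.\qedhere
\]
\end{proof}

\subsection{An endpoint estimate for the stochastic convolution}
Let $u\in L^4(\Omega\times(t_0,T)\times\cO)$ be progressively measurable, and set
\begin{equation}\label{eq:z}
z(t)=\int_{t_0}^te^{(t-s)(\Delta-R^2)}G_I(u(s))\,\dd\cW(s).
\end{equation}
By \eqref{eq:LipG}, $z\in L^2(\Omega;C([t_0,T];\Ls^2)\cap L^2(t_0,T;\Hs^1))$.

\begin{lemma}\label{l:convolution}
For $r\in[2,\infty)$,
\begin{equation}\label{eq:zsmall}
\E\int_{t_0}^T\|z\|_r^r\,\dd t\lesssim\kappa^r\,\E\int_{t_0}^T\Big\|\Big|\frac{\phi_\lambda(u)}{N(\lambda)}\Big|_I\Big\|_r^r\,\dd t\lesssim\Big(\frac\kappa\Lambda\Big)^r\E\int_{t_0}^T\|u\|_r^r\,\dd t .
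\end{equation}
Moreover,
\begin{equation}\label{eq:zgrad}
\E\int_{t_0}^T\|\nabla z\|_3^3\,\dd t\lesssim\kappa^3\,\E\int_{t_0}^T\|u\|_6^6\,\dd t,
\end{equation}
and $z\in C([t_0,T];L^4)$ a.s.\ if the right-hand side of \eqref{eq:zgrad} is finite.
\end{lemma}

\begin{proof}
Let $p_t\ge0$ be the kernel of $e^{t(\Delta-R^2)}$. Then $\|p_t\|_1\le1$ and $\|p_t\|_\infty\lesssim t^{-3/2}$, where on $\T^3$ we use $R\ge1$. By \eqref{eq:Q},
\[
\|p_t*|Q_N|\|_\infty\lesssim m_N(t):=\min\{1,(N^2t)^{-3/2}\},\qquad\int_0^\infty m_N(t)\,\dd t=3N^{-2}.
\]
The two terms in the minimum correspond to $\zeta=2$ and $\zeta=\infty$ in \eqref{eq:AGV}. Since $2|F(\xi)||F(\xi')|\le|F(\xi)|^2+|F(\xi')|^2$,
\begin{align*}
\big\|\varrho_N*[p_t(x-\cdot)F]\big\|_2^2
&=\iint p_t(x-\xi)p_t(x-\xi')\,F(\xi)\cdot F(\xi')\,Q_N(\xi-\xi')\,\dd\xi\,\dd\xi'\\
&\lesssim m_N(t)\,(p_t*|F|^2)(x).
\end{align*}
Write $z=\PP\tilde z$, where $\tilde z$ is defined like $z$ but without the projection. It suffices to estimate $\tilde z$. For a.e.\ $(t,x)$, the Burkholder--Davis--Gundy inequality gives $\E|\tilde z(t,x)|^r\lesssim\kappa^r\E S(t,x)^{r/2}$, where
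\[
S(t,x)=\int_{t_0}^t\int_Im_{N(\lambda)}(t-s)\,\big(p_{t-s}*|\phi_\lambda(u(s))|^2\big)(x)\,\dl\,\dd s .
\]
We estimate $S$ pathwise by duality. Let $0\le h\in L^{(r/2)'}((t_0,T)\times\cO)$, extended by zero in time. Let $\mathcal M_t$ and $\mathcal M_x$ be the Hardy--Littlewood maximal operators in time and in space. Since $p_t*h\lesssim\mathcal M_xh$ and $m_N$ is nonincreasing,
\[
\int_0^\infty m_N(t)\,\big(p_t*h(s+t,\cdot)\big)(\xi)\,\dd t\lesssim N^{-2}\,\mathcal M_t\mathcal M_xh(s,\xi)
\]
for every $N$. Therefore
\[
\iint Sh\,\dd x\,\dd t\lesssim\iint\Big|\frac{\phi_\lambda(u)}{N(\lambda)}\Big|_I^2\,\mathcal M_t\mathcal M_xh\,\dd\xi\,\dd s .
\]
Both maximal operators are bounded on $L^{(r/2)'}$, because $(r/2)'\in(1,\infty]$. This proves the first inequality in \eqref{eq:zsmall}. The second follows from $N(\lambda)\ge\Lambda\lambda$ and \eqref{eq:phi}.

Stochastic maximal $L^3$-regularity \cite{Kry99,NVW12} states that
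\[
\E\int_{t_0}^T\Big\|\nabla\int_{t_0}^te^{(t-s)\Delta}\Psi\,\dd\cW\Big\|_3^3\,\dd t\lesssim\E\int_{t_0}^T\|\Psi\|^3_{\gamma(\cU,L^3)}\,\dd t,
\]
uniformly in $T$. The factor $e^{-R^2(t-s)}$ only decreases the square function of the integral. So \eqref{eq:zgrad} follows from \eqref{eq:LipG}. The maximal estimate of \cite{NVW12} gives continuous paths in $B^{1/3}_{3,3}\hookrightarrow L^4$.
\end{proof}

\subsection{The a priori estimate}
The friction enters the equation only after projection. The next lemma shows that the pressure cannot cancel it.

\begin{lemma}\label{l:CZ}
For $v\in\Hs^1$ we have $\|v\|_6^3\lesssim\|\PP(|v|^2v)\|_2$.
\end{lemma}

\begin{proof}
We use the Calder\'on--Zygmund estimate for the $p$-Laplacian \cite{Iwa83,DM93}; see also \cite{BCDKS18} for local versions. Let $1<p\le q<\infty$ and $A(y)=|y|^{p-2}y$. If $U$ is a ball and $\pi\in W^{1,p}(2U)$ solves $\dv A(\nabla\pi)=\dv A(H)$ with $H\in L^q(2U)$, then
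\begin{equation}\label{eq:CZ}
\|\nabla\pi\|_{L^q(U)}\lesssim|U|^{\frac1q-\frac1p}\|\nabla\pi\|_{L^p(2U)}+\|H\|_{L^q(2U)} .
\end{equation}

Take $p=4/3$ and $q=2$. Write $|v|^2v=F+\nabla\pi$ with $F=\PP(|v|^2v)$. Both terms belong to $L^{4/3}\cap L^2$. The field $v=A(F+\nabla\pi)$ is divergence free, so
\[
\dv A(\nabla\pi)=\dv A(H),\qquad H:=A^{-1}\big(A(\nabla\pi)-A(F+\nabla\pi)\big).
\]
The map $A$ is globally $\frac13$-H\"older continuous. Hence $|H|\lesssim|F|$.

If $\cO=\R^3$, let $U$ increase to $\R^3$ in \eqref{eq:CZ}. This gives $\|\nabla\pi\|_2\lesssim\|F\|_2$. If $\cO=\T^3$, the identity $\|v\|_4^4=\langle F,v\rangle$ gives $\|v\|_4^3\le\|F\|_{4/3}$, and so $\|\nabla\pi\|_{4/3}\le2\|F\|_2$. Applying \eqref{eq:CZ} on a fixed ball containing a period cell, we again get $\|\nabla\pi\|_2\lesssim\|F\|_2$. In both cases $\|v\|_6^3=\|F+\nabla\pi\|_2\lesssim\|F\|_2$.
\end{proof}

\begin{proposition}\label{p:apriori}
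Let Assumptions \ref{a:noise} and \ref{a:B} and \eqref{eq:large} hold, with $C_0$ sufficiently large. Let $f\in L^2(t_0,T;\Ls^2)$, and let $u$ be a finite-energy solution on $[t_0,\tau]$, where $\tau\le T$. Suppose that $u(t_0)\in L^\infty(\Omega;\Hs^1)$ and
\[
X:=\kappa^4\,\E\int_{t_0}^\tau\|u\|_6^6\,\dd t<\infty .
\]
Let $z$ be given by \eqref{eq:z} with $I=(R,\infty)$ and with $\one_{[t_0,\tau]}u$ in place of $u$. Then
\[
\E\sup_{[t_0,\tau]}\|\nabla(u-z)\|_2^2+X\lesssim
\E\Big[\|\nabla u(t_0)\|_2^2+\kappa^2\|u(t_0)\|_4^4+\int_{t_0}^\tau\big(\|f\|_2^2+\kappa^4R^4\|u\|_2^2\big)\,\dd t\Big].
\]
\end{proposition}

\begin{proof}
Lemma \ref{l:convolution} applies, since $\|u\|_4^4\le\|u\|_2\|u\|_6^3$ and \eqref{eq:L2} holds.

\emph{Step 1: Regularity of $v=u-z$.} On $[t_0,\tau]$ we have, pathwise,
\[
\partial_tv-\Delta v=-B(u,u)+\cC(u)+R^2z+f,\qquad v(t_0)=u(t_0).
\]
Assumption \ref{a:B} gives $B(u,u)\in L^3_tH^{-1,3}$. By deterministic maximal regularity, its contribution to $v$ lies in $L^3_tH^{1,3}$. The other forcing terms lie in $L^2_tL^2$ by \eqref{eq:LipC}. Their contribution, and that of the initial value, lies in $C_tH^1\cap L^2_tH^2\hookrightarrow L^3_tH^{1,3}$. With \eqref{eq:zgrad} we obtain $\nabla u\in L^3_tL^3$, and hence $B(u,u)\in L^2_tL^2$. It follows that a.s.
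\[
v\in H^1(t_0,\tau;\Ls^2)\cap L^2(t_0,\tau;\Hs^2)\cap C([t_0,\tau];\Hs^1).
\]

\emph{Step 2: A pathwise inequality.} By Lemma \ref{l:friction}, $\partial_tv-\Delta v+\beta\PP(|v|^2v)=\Phi$, where
\[
\Phi=f+R^2z-B(u,u)+\beta\PP\big[|v|^2v-|u|^2u\big]+\beta\PP\big[(1-\vartheta_R(|u|))|u|^2u\big]+\cE_R(u).
\]
Expand the squared $L^2$-norm of the left-hand side. Since $\Delta v$ is divergence free,
\[
\langle-\Delta v,\PP(|v|^2v)\rangle=\langle\nabla v,\nabla(|v|^2v)\rangle\ge0 .
\]
Lemma \ref{l:CZ} therefore gives an absolute constant $c>0$ such that
\begin{equation}\label{eq:diff}
\frac{\dd}{\dd t}\Big(\|\nabla v\|_2^2+\frac\beta2\|v\|_4^4\Big)+cD\le\|\Phi\|_2^2,
\qquad D:=\|\Delta v\|_2^2+\kappa^4\|v\|_6^6 .
\end{equation}
Put $a=\kappa^4\|z\|_6^6$ and $b=\kappa\|\nabla z\|_3^3$. Integration by parts yields $\|\nabla v\|_3^2\lesssim\|v\|_6\|\Delta v\|_2$. Thus
\begin{equation}\label{eq:Dab}
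\kappa\|\nabla v\|_3^3\lesssim D,\qquad\kappa\|\nabla u\|_3^3\lesssim D+b,\qquad\kappa^4\|u\|_6^6\lesssim D+a .
\end{equation}
From Assumption \ref{a:B}, \eqref{eq:E1} and \eqref{eq:Dab} we get
\begin{align*}
\|B(u,u)\|_2^2&\le\frac{K^2}{\kappa^2}\big(\kappa^4\|u\|_6^6\big)^{1/3}\big(\kappa\|\nabla u\|_3^3\big)^{2/3}\lesssim\frac{K^2}{\kappa^2}(D+a+b),\\
\beta^2\big\||v|^2v-|u|^2u\big\|_2^2+\|\cE_R(u)\|_2^2&\lesssim(D+a)^{2/3}a^{1/3}+\frac{\kappa^2}{\Lambda^2}D .
\end{align*}
Also $(1-\vartheta_R(|u|))|u|^3\le4R^2|u|$. By \eqref{eq:large} and Young's inequality,
\[
\|\Phi\|_2^2\le\Big(\frac c4+\frac C{C_0^2}\Big)D+Ca+\frac C{C_0^2}\,b+C\big(\|f\|_2^2+R^4\|z\|_2^2+\kappa^4R^4\|u\|_2^2\big),
\]
with $C$ independent of $C_0$. For large $C_0$ the first term is absorbed in \eqref{eq:diff}.

\emph{Step 3: Conclusion.} Let $Z$ be the right-hand side of the asserted estimate. We integrate \eqref{eq:diff}, use the last bound in \eqref{eq:Dab}, and take expectations:
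\[
\E\sup_{[t_0,\tau]}\|\nabla v\|_2^2+X\lesssim Z+\E\int_{t_0}^\tau\big(a+C_0^{-2}b+R^4\|z\|_2^2\big)\,\dd t .
\]
By \eqref{eq:zsmall} with $r=6$, \eqref{eq:zgrad}, and \eqref{eq:zsmall} with $r=2$, the last expectation is at most a constant times $C_0^{-6}X+C_0^{-2}X+Z$. Since $X<\infty$, the claim follows for large $C_0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:global}}
We first state the form of the local theory that we need. It is due to Agresti and Veraar \cite{AV22a,AV22b}; see also \cite[Theorems 4.5 and 4.7]{AGVa}, with zero shift indices.

Let $X_\theta=\Hs^{2\theta-1}$, $p>2$, $\alpha\in[0,p/2-1)$ and $Y=\Bs^{1-2(1+\alpha)/p}_{2,p}$. Consider
\[
\dd u=[\Delta u+\Phi_1(u)+\Phi_2(u)+f]\,\dd t+\Phi_3(u)\,\dd\cW,\qquad f\in L^\infty_{\loc}([0,\infty);X_0),
\]
where $\Phi_1,\Phi_2:X_1\to X_0$ and $\Phi_3:X_1\to\gamma(\cU,X_{1/2})$ vanish at zero. Suppose that for each $j$
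\[
\|\Phi_j(u)-\Phi_j(w)\|\le C\big(1+\|u\|_{X_{\theta_j}}^{\rho_j}+\|w\|_{X_{\theta_j}}^{\rho_j}\big)\|u-w\|_{X_{\theta_j}},
\]
where
\begin{equation}\label{eq:crit}
0<1-\theta_j<\frac{1+\alpha}p\le\frac{1+\rho_j}{\rho_j}(1-\theta_j).
\end{equation}
Then every $\cF_0$-measurable $u_0:\Omega\to Y$ has a unique maximal local solution $(u,\sigma)$, with $\sigma>0$ a.s. There are stopping times $\sigma_n\uparrow\sigma$ with $u\in L^p(0,\sigma_n,t^\alpha\dd t;X_1)\cap C([0,\sigma_n];Y)$. Moreover, for $t_0>0$,
\begin{equation}\label{eq:criterion}
\Prob\Big(t_0<\sigma<\infty,\ \sup_{[t_0,\sigma)}\|u\|_Y+\|u\|_{L^p(t_0,\sigma;X_1)}<\infty\Big)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:global}]
\emph{Step 1: Local existence.} Take $p=8$ and $\alpha=1$, so that $Y=\Bs^{1/2}_{2,8}$. We have $L^{6/5}\hookrightarrow H^{-1}$ and $H^{2/3}\hookrightarrow L^{18/5}$. So \eqref{eq:LipC} shows that $\cC$ is admissible with $(\rho,\theta)=(2,\frac56)$. Since $H^{3/4}\hookrightarrow L^4$, Assumption \ref{a:B} and \eqref{eq:LipG} show that $B$ and $G$ are admissible with $(\rho,\theta)=(1,\frac78)$. In all three cases \eqref{eq:crit} holds, with equality on the right.

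Let $(u,\sigma)$ be the maximal solution. By H\"older's inequality, $L^8(0,T,t\,\dd t)\hookrightarrow L^3(0,T)$. Also $\|u\|_4^4\lesssim\|u\|_2\|u\|_{H^1}^3$. Hence $u$ is a finite-energy solution on each $[0,\sigma_n\wedge T]$, and \eqref{eq:energy} holds on $[0,\sigma)$.

\emph{Step 2: Restarting.} By Fubini's theorem, for a.e.\ $t_0>0$ we have $u(t_0)\in\Hs^1$ a.s.\ on $\{\sigma>t_0\}$. Fix such a $t_0$. Let $T>t_0$, $M>0$ and
\[
\Gamma=\{\sigma>t_0,\ \|u(t_0)\|_{H^1}\le M\}\in\cF_{t_0}.
\]
On $\Gamma$, let $\tau_n$ be the minimum of $\sigma_n\vee t_0$, $T$, and the first time $t$ at which $\int_{t_0}^t\|u\|_6^6\,\dd s=n$. Off $\Gamma$, put $\tau_n=t_0$. The weight is bounded below on $[t_0,T]$, so $\tau_n\uparrow\sigma\wedge T$ on $\Gamma$.

Apply Proposition \ref{p:apriori} to $\one_\Gamma u$ on $[t_0,\tau_n]$. By \eqref{eq:L2} its right-hand side is bounded uniformly in $n$. Therefore
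\[
\E\,\one_\Gamma\int_{t_0}^{\sigma\wedge T}\|u\|_6^6\,\dd t<\infty .
\]
Let $z$ be the convolution \eqref{eq:z} associated with $\one_\Gamma\one_{[t_0,\sigma\wedge T)}u$. On $[t_0,\tau_n]$ it agrees with the convolution in the proposition. So $\nabla(u-z)$ is bounded in $L^2$ on $[t_0,\sigma\wedge T)$, a.s.\ on $\Gamma$. By Lemma \ref{l:convolution}, $z\in C([t_0,T];L^2\cap L^4)$. Together with \eqref{eq:L2} this gives
\[
\sup_{[t_0,\sigma\wedge T)}\big(\|u\|_2+\|u\|_4\big)<\infty\qquad\text{a.s.\ on }\Gamma .
\]

\emph{Step 3: Global existence.} By Step 2 and the estimates of Step 1, a.s.\ on $\Gamma$ the quantities $\|B(u,u)\|_{H^{-1}}$, $\|\cC(u)\|_{H^{-1}}$ and $\|G(u)\|_{\HS}$ are bounded on $[t_0,\sigma\wedge T)$. Stochastic maximal $L^r$-regularity for the heat equation \cite{NVW12}, localized by stopping times, gives
\[
u\in L^r(t_0,\sigma\wedge T;\Hs^1)\cap C([t_0,\sigma\wedge T];\Bs^{1-2/r}_{2,r})\qquad\text{a.s.\ on }\Gamma,
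\]
for every $r\in(2,\infty)$. By \eqref{eq:criterion}, $\sigma>T$ a.s.\ on $\Gamma$. Let $M,T\to\infty$ and then $t_0\downarrow0$. This proves that $\sigma=\infty$ a.s., and it proves \eqref{eq:regular}.

\emph{Step 4: The estimate \eqref{eq:moment}.} Let $u_0\in\Hs^1$. The local theory also applies with $p=8$, $\alpha=0$ and $\theta_j=\frac9{10}$. By uniqueness, the resulting local solution agrees with $u$. Hence $u\in L^8(0,T;\Hs^1)$ a.s., and Step 2 can be carried out with $t_0=0$. Letting $n\to\infty$ in Proposition \ref{p:apriori} gives \eqref{eq:moment}.
\end{proof}

\subsection{Proof of Theorem \ref{t:energy}}\label{ss:stability}
We split the noise at a speed $L$. The part below $L$ is Lipschitz and costs a factor $\exp(CL^4)$ in Gronwall's inequality. The part above $L$ acts as a monotone friction, up to an error of size $\exp(-L^5/2)$.

\begin{proposition}\label{p:stability}
Assume the hypotheses of Theorem \ref{t:energy}. Let $u_1,u_2$ be finite-energy solutions on $[0,T]$ with forces $f_1,f_2$ and possibly random initial values. Suppose that $\|u_i(0)\|_2+\|f_i\|_{L^1(0,T;L^2)}\le M$ a.s. Then $\E\int_0^T\|u_i\|_4^4\,\dd t\le C$, and \eqref{eq:holder} holds.
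\end{proposition}

\begin{proof}
Constants may now depend on $M,T,\kappa,R$, but not on the parameters $L$ and $n$ below. By the energy identity,
\begin{equation}\label{eq:energybound}
\sup_{t\le T}\|u_i\|_2\le M,\qquad\int_0^T\|u_i\|_{H^1}^2\,\dd t\le C\qquad\text{a.s.}
\end{equation}
Let $\tau$ be the minimum of $T$ and the first time at which $\int_0^t(\|u_1\|_4^4+\|u_2\|_4^4)\,\dd s=n$. Put
\[
w=u_1-u_2,\qquad Y_n=\E\int_0^\tau\big(\|u_1\|_4^4+\|u_2\|_4^4\big)\,\dd t\le n .
\]

\emph{Step 1: High speeds.} Let $L\ge\max\{R,1\}$,\[
I=(L,\infty),\qquad J=(R,L],\qquad\varepsilon=\exp(-L^5/2).
\]
By \eqref{eq:fast}, $\sup_{\lambda>L}\lambda^2/N(\lambda)\le C\varepsilon$. So \eqref{eq:phi} gives $|\phi_\lambda(y)/N(\lambda)|_I\le C\varepsilon\one_{\{|y|>1\}}$. Let $z_i$ be the convolution \eqref{eq:z} of $G_I(\one_{[0,\tau]}u_i)$, and let $z=z_1-z_2$. The set $\{|u_i(t)|>1\}$ has measure at most $M^2$. Hence \eqref{eq:zsmall}, \eqref{eq:E2} and \eqref{eq:energybound} yield
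\begin{equation}\label{eq:errors}
\E\int_0^T\|z\|_r^r\,\dd t\le C\varepsilon^r\quad(r=2,4),\qquad
\int_0^T\|\cE_L(u_i)\|_2^2\,\dd t\le C\varepsilon^2 .
\end{equation}

\emph{Step 2: Low speeds.} By Lemma \ref{l:friction}, $\cC(u)=-\beta\PP(|u|^2u)+\cK(u)+\cE_L(u)$, where
\[
\cK(u)=\cC_J(u)+\beta\PP\big[(1-\vartheta_L(|u|))|u|^2u\big].
\]
We claim that
\begin{equation}\label{eq:lowLip}
\|G_J(u_1)-G_J(u_2)\|_{\HS}\le CL\|w\|_2,\qquad
\|\cK(u_1)-\cK(u_2)\|_{H^{-1}}\le CL^2\|w\|_2 .
\end{equation}
The first bound follows from \eqref{eq:square} and \eqref{eq:phi}.

For the second, note that $(1-\vartheta_L(|y|))|y|^2y$ equals $L^3$ times a fixed test function of $y/L$. It is thus Lipschitz with constant $CL^2$. It remains to estimate the two terms in \eqref{eq:twoterms}, with $J$ in place of $I$. By \eqref{eq:phi} and \eqref{eq:MZ}, the first is bounded in $L^{6/5}$ by
\[
C\|w\|_2\,\big\||u_1|^2\one_{\{|u_1|<2L\}}\big\|_3\le CL^{4/3}M^{2/3}\|w\|_2 .
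\]
The second is bounded in $L^2$ by $CL^2\|w\|_2$. This proves \eqref{eq:lowLip}.

\emph{Step 3: Monotonicity.} On $[0,\tau]$ the process $\eta=w-z$ satisfies $\eta(0)=w(0)$ and
\begin{align*}
\dd\eta=\big[&\Delta\eta-\PP\dv(u_1\otimes u_1-u_2\otimes u_2)-\beta\PP(|u_1|^2u_1-|u_2|^2u_2)+\cK(u_1)-\cK(u_2)\\
&+\cE_L(u_1)-\cE_L(u_2)+R^2z+f_1-f_2\big]\,\dd t+\big[G_J(u_1)-G_J(u_2)\big]\,\dd\cW .
\end{align*}
Put $V=(|u_1|+|u_2|)^2\ge|w|^2$. Then
\begin{gather*}
|u_1\otimes u_1-u_2\otimes u_2|^2\le V|w|^2,\\
(|u_1|^2u_1-|u_2|^2u_2)\cdot w=\tfrac12(|u_1|^2+|u_2|^2)|w|^2+\tfrac12(|u_1|^2-|u_2|^2)^2\ge\tfrac14V|w|^2 .
\end{gather*}
In It\^o's formula for $\|\eta\|_2^2$, the convective and cubic terms therefore contribute at most
\[
\|\nabla\eta\|_2^2+\Big(1-\frac\beta2\Big)\int_\cO V|w|^2\,\dd x+2\beta\big(\|u_1\|_4^3+\|u_2\|_4^3\big)\|z\|_4 .
\]
Since $\beta\ge6$, the middle term is at most $-\|w\|_4^4$. By \eqref{eq:lowLip}, the terms with $\cK$ and the It\^o correction contribute at most
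\[
\|\nabla\eta\|_2^2+CL^4\big(\|\eta\|_2^2+\|z\|_2^2\big).
\]
The two gradient terms are absorbed by the dissipation $2\|\nabla\eta\|_2^2$. For the force we use $2\langle f_1-f_2,\eta\rangle\le\|f_1-f_2\|_2(1+\|\eta\|_2^2)$. The terms with $\cE_L$ and $R^2z$ are estimated by the Cauchy--Schwarz inequality. The stochastic integral is a martingale by \eqref{eq:lowLip} and \eqref{eq:energybound}.

Taking expectations and using \eqref{eq:errors}, we obtain
\begin{align*}
\E\|\eta(t\wedge\tau)\|_2^2+\E\int_0^{t\wedge\tau}\|w\|_4^4\,\dd s
&\le\delta+CL^4\varepsilon^2+C\varepsilon Y_n^{3/4}\\
&\quad+\int_0^t\big(CL^4+\|f_1-f_2\|_2\big)\,\E\|\eta(s\wedge\tau)\|_2^2\,\dd s .
\end{align*}
By Gronwall's inequality,
\begin{equation}\label{eq:gronwall}
\E\int_0^\tau\|w\|_4^4\,\dd t\le Ce^{CL^4}\Big(\delta+e^{-L^5/2}\big(1+Y_n^{3/4}\big)\Big).
\end{equation}

\emph{Step 4: Conclusion.} First compare $u_i$ with the zero solution, for $L=\max\{R,1\}$. Then \eqref{eq:gronwall} reads $Y_n\le C(1+Y_n^{3/4})$. Letting $n\to\infty$ gives $\E\int_0^T\|u_i\|_4^4\,\dd t\le C$.

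We return to $u_1,u_2$, for which $Y_n$ is now bounded uniformly in $n$. If $\delta=0$, let $n\to\infty$ and $L\to\infty$ in \eqref{eq:gronwall} to get $w=0$. If $\delta>0$ is small, choose $L^5=2\log(1/\delta)$. Then $e^{CL^4}\le C\delta^{-1/2}$, and so
\[
\E\int_0^T\|w\|_4^4\,\dd t\le C\delta^{1/2}.
\]
For the remaining values of $\delta$ this follows from the bound on $u_i$.

Finally, apply It\^o's formula to $\|w\|_2^2$. Use \eqref{eq:LipG} with $q=2$, \eqref{eq:LipC} with $q=4/3$, the bound $\|w\|_2\le2M$, and the Burkholder--Davis--Gundy inequality. This gives
\[
\E\sup_{t\le T}\|w\|_2^2+\E\int_0^T\|\nabla w\|_2^2\,\dd t\le C\delta+C\,\E\int_0^T(\|u_1\|_4+\|u_2\|_4)^2\|w\|_4^2\,\dd t .
\]
By the Cauchy--Schwarz inequality the last term is at most $C\delta^{1/4}$. Since $\delta\le C$, \eqref{eq:holder} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:energy}]
Pathwise uniqueness and assertion (2) are contained in Proposition \ref{p:stability}.

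For existence, fix $T$. Choose $u_0^k\in\Hs^1$ converging to $u_0$ in $\Ls^2$, and $f^k\in L^\infty(0,\infty;\Ls^2)$ converging to $f$ in $L^1(0,T;\Ls^2)$. Theorem \ref{t:global} provides global solutions $u^k$. By \eqref{eq:holder} they form a Cauchy sequence in
\[
L^2\big(\Omega;C([0,T];\Ls^2)\cap L^2(0,T;\Hs^1)\big)\cap L^4(\Omega\times(0,T)\times\cO).
\]
Assumption \ref{a:B} and Lemma \ref{l:basic} allow us to pass to the limit in each term of \eqref{eq:SNS}. By uniqueness, the limits for different $T$ define a global finite-energy solution $u$. Like every such solution, it satisfies \eqref{eq:energy}.

For (1), note that $u(t_0)\in\Hs^1$ a.s.\ for a.e.\ $t_0>0$. Theorem \ref{t:global}, started at $t_0$, gives a global regular solution with initial value $u(t_0)$. By \eqref{eq:L2} this initial value is bounded in $\Ls^2$. So Proposition \ref{p:stability} shows that the new solution equals $u$ on $[t_0,\infty)$. Letting $t_0\downarrow0$ proves \eqref{eq:regular}.
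\end{proof}

Theorem \ref{t:intro} follows by taking $N(\lambda)=\Lambda\lambda\exp(\lambda^5)$. The local Lipschitz bound stated there is a consequence of \eqref{eq:cov} and \eqref{eq:phi}.

\end{document}
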